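\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fJ}{\mathfrak{J}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Operators modulo compacts and definable $\mathrm{K}$-homology]
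{The classification of operators modulo compacts and the range of definable $\mathrm{K}$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that unitary equivalence modulo compacts of bounded operators on a separable Hilbert space is a complete analytic relation. Indeed, the set of operators that absorb the unilateral shift is already complete analytic. Hence no Borel criterion extends the Brown--Douglas--Fillmore classification from essentially normal operators to all operators. We also determine the range of definable $\K$-homology: the definable groups that occur for separable C*-algebras are exactly the groups with a non-Archimedean abelian Polish cover. Both results rest on an exact computation of the $\K$-homology of C*-algebras built from property (T).
\end{abstract}

\maketitle

\section*{Introduction}

Let $H$ be the separable infinite-dimensional Hilbert space. For $R,R'\in B(H)$, write $R\approx R'$ if $R'$ is a compact perturbation of a unitary conjugate of $R$. The study of this relation goes back to Weyl and von Neumann, who classified self-adjoint operators by their essential spectra. Brown, Douglas, and Fillmore classified the essentially normal operators by adding one more invariant, the Fredholm index function \cite{BDF73}. Their method was to view an operator as an extension, by the compact operators, of the C*-algebra $A$ that it generates in the Calkin algebra. Together with Voiculescu's theorem \cite{Voi}, this led to the semigroup $\Ext(A)$ and to the $\K$-homology groups $\K^0(A)$ and $\K^1(A)$ of a separable C*-algebra \cite{BDF77,HR}.

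These groups are often uncountable, and their natural topology need not be Hausdorff \cite{Dad}. Lupini showed that they are \emph{definable groups} \cite{Lup}. In particular, over a fixed separable C*-algebra, equivalence of invertible extensions is a Borel relation. He also proved that the definable structure distinguishes C*-algebras that the abstract groups do not. His computations use the Universal Coefficient Theorem (UCT), which reduces them to the definable homological algebra of \cite{BLP}.

Two basic questions remain. The first is the one from which the subject started: can \emph{arbitrary} operators be classified up to $\approx$ by invariants of this kind? The second is which definable groups occur as $\K$-homology groups when the UCT is not assumed. We answer both.

Let $S$ be the unilateral shift. An essentially normal operator $R$ satisfies $R\oplus S\approx R$ precisely when its essential spectrum contains the unit disc. For general operators, this condition is as complicated as its form allows.

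\begin{maintheorem}\label{Thm:A}
The set of $R\in B(H)$ such that $R\oplus S\approx R$ is complete analytic. Consequently, $\approx$ is a complete analytic subset of $B(H)\times B(H)$, and it is not Borel. The same holds for unitary equivalence in the Calkin algebra.
\end{maintheorem}

It follows that $\approx$ has no Borel assignment of complete invariants whose equivalence is itself Borel. This excludes invariants with values in any definable set or group.

Recall that a Polish group is \emph{non-Archimedean} if its open subgroups form a neighborhood basis of the identity. A \emph{group with a non-Archimedean abelian Polish cover} is a quotient $\hat G/N$, where $\hat G$ is a non-Archimedean abelian Polish group and $N$ is a subgroup with a finer non-Archimedean Polish group topology.

\begin{maintheorem}\label{Thm:B}
Fix $p\in\{0,1\}$. A definable group is definably isomorphic to $\K^p(A)$ for some separable C*-algebra $A$ if and only if it is definably isomorphic to a group with a non-Archimedean abelian Polish cover.
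\end{maintheorem}

Under the UCT, a countable $\K$-homology group is finitely generated. By Theorem \ref{Thm:B}, in general every countable abelian group occurs, for instance $\mathbb{Q}$. So does $\lim^1$ of every tower of countable abelian groups. Since non-Archimedean Polishable subgroups of $\Z^\omega$ have arbitrarily high Borel rank \cite{LupC}, the Borel relations found in \cite{Lup} admit no common bound on their rank.

Theorem \ref{Thm:A} is an operator-theoretic counterpart of the theorem of Foreman, Rudolph, and Weiss that isomorphism of ergodic transformations is complete analytic \cite{FRW}. It contrasts with the theorem of Hjorth and T\"ornquist that unitary equivalence \emph{without} compact perturbations is Borel \cite{HT}. For self-adjoint operators, bounded or not, the complexity of $\approx$ was studied by Ando and Matsuzawa \cite{AM}. A common way to show that a relation is complete analytic is to reduce isomorphism of countable graphs to it. That is impossible here.

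\begin{maintheorem}\label{Thm:C}
Neither of the relations $\approx$ and isomorphism of countable graphs is Borel reducible to the other.
\end{maintheorem}

Our main tool is a separable C*-algebra $W$ such that $\K^1(W)=0$ and $\K^0(W)$ is a direct \emph{sum} of infinitely many copies of $\Z$, where the UCT would predict a direct product. Property (T) has long been a source of such discrepancies. Skandalis used it to disprove the UCT for non-nuclear algebras \cite{Ska}, and Wassermann used it to construct non-invertible extensions \cite{Was}; see also \cite{MT}. Our algebra is a modification of Wassermann's. The homomorphism $\Theta$ on its dual algebra that we use is essentially due to Farah \cite{Far} and Farah--Szab\'o \cite{FS}. The new step is to adjoin the universal tuple of a noncommutative convex set, namely the polar of the given finite-dimensional representations. This makes the $\K$-theory of the kernel of $\Theta$ vanish, and so turns an obstruction into an exact computation. For the necessity of the condition in Theorem \ref{Thm:B}, the closest earlier result is the Milnor sequence of Willett and Yu \cite{WY}, which we do not use. The algebra $W$ is not nuclear, and our results leave the UCT problem for nuclear C*-algebras untouched.

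Section \ref{Sec:prelim} collects what we need about definable groups and Kasparov theory. Section \ref{Sec:W} constructs $W$ and its variants and computes their $\K$-homology. Theorem \ref{Thm:B} is proved in Section \ref{Sec:range}. Theorems \ref{Thm:A} and \ref{Thm:C} are proved in Section \ref{Sec:operators}, which does not depend on Section \ref{Sec:range}.

\section{Definable groups and Kasparov theory}\label{Sec:prelim}

This section fixes notation and lists the known results that we use. We write $\omega=\{0,1,\dots\}$, and $\Z^{(I)}$ for the free abelian group with basis $(\delta_i)_{i\in I}$. The algebra of compact operators is $\cK$ or $\cK(H)$, and $\equiv$ denotes equality modulo compacts. The Borel structure on $B(H)$ is the one given by the strong-* topology.

\subsection{Definable groups}

A \emph{definable set} is a quotient of a standard Borel space by a Borel idealistic equivalence relation. A map between definable sets is \emph{definable} if it has a Borel lift. Definable groups are the group objects of this category. A subgroup $N$ of a Polish abelian group $\hat G$ is \emph{Polishable} if it has a finer Polish group topology, and then $\hat G/N$ is a definable group. We use the following facts from \cite[Sections 1, 4, and 5]{Lup}.

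\begin{itemize}
\item[(D1)] A definable bijection between definable sets has a definable inverse.
\item[(D2)] For separable $A$, the groups $\K^p(A)$ are definable, and $\K^p(C_0(\mathbb{R})\otimes A)$ is definably isomorphic to $\K^{1-p}(A)$. The definable structure of $\K^0(A)$ is given by the Polish space of Cuntz pairs described below. Each $\alpha\in\KK(A,B)$ induces definable homomorphisms $\alpha^*:\K^p(B)\to\K^p(A)$.
\end{itemize}

An analytic set is \emph{complete analytic} if every analytic subset of a Polish space is a Borel preimage of it. In the Polish space of nonempty trees $T\subseteq\omega^{<\omega}$, the trees with an infinite branch form such a set \cite[Section 27.A]{Kec}.

\subsection{Pictures of $\K$-homology}

Suppose that $A$ is a separable C*-algebra, with unitization $A^+$. A unital representation is \emph{ample} if it sends no nonzero element to a compact operator. If $\rho$ is an ample representation of $A^+$, then
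\[
\K^p(A)=\K_{1-p}(\fD_\rho),\qquad\text{where}\qquad
\fD_\rho=\{X: X\rho(a)\equiv\rho(a)X\text{ for all }a\in A\}.
\]
The index pairing $\langle[U],[P]\rangle$ of a unitary $U\in\fD_\rho$ with a projection $P\in M_d(A)$ is the Fredholm index of the compression of $1\otimes U$ to the range of $\rho(P)$. A *-homomorphism $\varphi:A\to\cK$ has a class in $\K^0(A)$, and $\langle[\varphi],[P]\rangle$ is the rank of $\varphi(P)$. See \cite[Chapters 5, 7, and 8]{HR}.

Voiculescu's theorem \cite{Voi} says the following. If $\rho,\varphi$ are unital representations of a separable C*-algebra on separable spaces, and $\varphi(a)=0$ whenever $\rho(a)$ is compact, then $\rho\oplus\varphi$ and $\rho$ are unitarily equivalent modulo compacts.

A \emph{Cuntz pair} for $A$ is a pair $\alpha=(\alpha_+,\alpha_-)$ of representations on one separable Hilbert space with $\alpha_+(a)\equiv\alpha_-(a)$ for all $a$. It is \emph{degenerate} if $\alpha_+=\alpha_-$. Convergence of Cuntz pairs means pointwise strong-* convergence of $\alpha_\pm$ together with pointwise norm convergence of $\alpha_+-\alpha_-$. The path components form $\K^0(A)$. More generally, for separable $B$, the group $\KK(A,B)$ consists of the homotopy classes of pairs of *-homomorphisms $A\to M(B\otimes\cK)$ that agree modulo $B\otimes\cK$.

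Such a pair $\alpha$ determines a *-homomorphism $q(\alpha):qA\to B\otimes\cK$ on Cuntz's separable algebra $qA$, depending continuously on $\alpha$. This identifies $\KK(A,B)$ with the set of homotopy classes of *-homomorphisms $qA\to B\otimes\cK$. The canonical map $qA\to A$ is a $\KK$-equivalence, and it pulls $[\alpha]$ back to $[q(\alpha)]$. In particular, every element of $\K^0(qA)$ is the class of a *-homomorphism $qA\to\cK$. See \cite{Cun} and \cite[Chapters 4 and 5]{JT}.

\subsection{Realizable homomorphisms}

The $\KK$-category of separable C*-algebras is triangulated, and countable $c_0$-sums are coproducts in it \cite[Section 2]{MN}. Thus $\K$-homology takes triangles to six-term exact sequences, and sums to products. Call a morphism a \emph{weak equivalence} if it induces bijections on $\K^0$ and $\K^1$. This means that the third term of its triangle has trivial $\K$-homology.

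\begin{definition}
Suppose that $A,B$ are separable C*-algebras. A homomorphism $f:\K^0(B)\to\K^0(A)$ is \emph{realizable} if $f=\alpha^*(\beta^*)^{-1}$ for some separable $B'$, some $\alpha\in\KK(A,B')$, and some weak equivalence $\beta\in\KK(B,B')$.
\end{definition}

The next lemma is the usual calculus of fractions.

\begin{lemma}\label{Lem:fractions}
\begin{enumerate}
\item Countably many realizable homomorphisms defined on $\K^0(B)$ can be realized using the same $\beta$.
\item Sums, differences, and compositions of realizable homomorphisms are realizable.
\item If $\K^1(A)=\K^1(B)=0$, then the inverse of a realizable bijection $\K^0(B)\to\K^0(A)$ is realizable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f_n=\alpha_n^*(\beta_n^*)^{-1}$, and complete $\beta_n$ to a triangle $N_n\to B\to B_n$. Let $\beta:B\to B'$ be the cone of $\bigoplus_nN_n\to B$. It is a weak equivalence. Its composition with $N_n\to B$ vanishes, so $\beta=\gamma_n\beta_n$ for some $\gamma_n$. Then $f_n=(\gamma_n\alpha_n)^*(\beta^*)^{-1}$.

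(2) Sums and differences are covered by (1). Suppose that $f=\alpha^*(\beta^*)^{-1}$ and $f_1=\alpha_1^*(\beta_1^*)^{-1}$, where $\beta:B\to B'$, $\alpha_1:B\to C'$, and $\beta_1:C\to C'$. Complete $\beta$ to a triangle $N\to B\to B'$, and let $\beta_2:C'\to C''$ be the cone of $N\to B\to C'$. Then $\beta_2$ is a weak equivalence and $\beta_2\alpha_1=\gamma\beta$ for some $\gamma$. Hence $ff_1=(\gamma\alpha)^*((\beta_2\beta_1)^*)^{-1}$.

(3) In this case $\alpha$ is a weak equivalence too, and we can exchange $\alpha$ and $\beta$.
\end{proof}

\section{C*-algebras with free $\K$-homology}\label{Sec:W}

Here we build C*-algebras from the finite-dimensional representations of a property (T) group, and we show that these representations form a basis of the $\K$-homology.

\subsection{Tame tuples}

Let $\Gamma=\mathrm{SL}_3(\Z)$, with a finite symmetric generating set $\Sigma$. By property (T) \cite{BHV}, there is $\theta\in(0,1)$ such that every unitary representation $u$ of $\Gamma$ satisfies $|\Sigma|^{-1}\sum_{g\in\Sigma}u(g)\le\theta$ on the orthogonal complement of its invariant vectors.

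Let $\PP$ be the set of primes. For $\ell\in\PP$, let $\pi_\ell$ be the representation of $\Gamma$ on the space $E_\ell$ of functions of mean zero on the projective plane over $\mathbb{F}_\ell$. The action on this plane is doubly transitive, so $\pi_\ell$ is irreducible. Its dimension is $d_\ell=\ell^2+\ell$. By Schur's lemma, $\bar\pi_\ell\otimes\pi_{\ell'}$ has no nonzero invariant vector for $\ell\ne\ell'$. For $\ell=\ell'$ the invariant vectors are the multiples of
\[
\Omega_\ell=d_\ell^{-1/2}\sum_a\bar\varepsilon_a\otimes\varepsilon_a,
\]
where $(\varepsilon_a)$ is any orthonormal basis of $E_\ell$. For a tuple $y=(y_g)_{g\in\Sigma}$ in a C*-algebra, set
\[
M_\ell(y)=\re\Big(\frac1{|\Sigma|}\sum_{g\in\Sigma}\bar\pi_\ell(g)\otimes y_g\Big).
\]

\begin{definition}
A tuple $y$ is \emph{tame} if it consists of contractions and $M_\ell(y)\le\theta$ for every $\ell\in\PP$. We let $U_s$ be the universal C*-algebra generated by $s$ tame tuples $x^1,\dots,x^s$.
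\end{definition}

The zero tuple is tame, and tameness is preserved by products and *-homomorphisms, so $U_s$ exists. If $y$ is tame and $t\in[0,1]$, then $ty$ is tame. Scaling the generators therefore shows that $U_s$ is contractible.

\begin{definition}
A \emph{labeling} of a countable set $I$ is a finite sequence $\sigma=(\sigma_1,\dots,\sigma_s)$ of injections $I\to\PP$ such that $\sigma_1(i)/4\le\sigma_j(i)\le\sigma_1(i)$ for all $i,j$. Identify each $E_{\sigma_j(i)}$ with a subspace of $E_{\sigma_1(i)}$. We let $W_\sigma$ be the C*-subalgebra of $U_s\oplus\prod_{i\in I}B(E_{\sigma_1(i)})$ generated by the elements
\[
w^j_g=x^j_g\oplus\big(\pi_{\sigma_j(i)}(g)\oplus0\big)_{i\in I}\qquad(1\le j\le s,\ g\in\Sigma).
\]
We write $\ev_i:W_\sigma\to B(E_{\sigma_1(i)})$ for the $i$-th coordinate. When $s=1$ and $\sigma_1$ is the inclusion of a subset $I\subseteq\PP$, we write $W_I$. Finally, $W=W_\PP$, with generators $w_g$.
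\end{definition}

For $i\in I$ and $\ell=\sigma_1(i)$, consider
\[
P_i=(1-\theta)^{-1}\big(M_\ell(w^1)-\theta\big)_+\in B(\bar E_\ell)\otimes W_\sigma .
\]
Its $i$-th coordinate is the projection onto $\CC\Omega_\ell$. All of its other coordinates vanish, including the one in $U_s$. The matrix entries of $P_i$ span the $i$-th factor $B(E_\ell)$, which is therefore contained in $W_\sigma$.

\subsection{The dual algebra}

Fix a labeling $\sigma$, a separable Hilbert space $L$, and a representation $\rho_\infty$ of $U_s$ on a separable space $H_\infty$. Let $\rho=\rho_\infty\oplus\bigoplus_i(\ev_i\otimes1_L)$ be the resulting representation of $W_\sigma$ on
\[
H_\rho=H_\infty\oplus\bigoplus_{i\in I}E_{\sigma_1(i)}\otimes L .
\]
Denote the projections onto these summands by $Q_\infty$ and $Q_i$. Let $\fD$ be the algebra of operators that commute with $\rho(W_\sigma)$ modulo compacts. Define isometries
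\[
J^j_i:L\to\bar E_{\sigma_j(i)}\otimes Q_iH_\rho,\qquad\eta\mapsto\Omega_{\sigma_j(i)}\otimes\eta,
\]
and put $J_i=J_i^1$. Inspecting each summand gives
\begin{equation}\label{eq:gap}
M_\ell(\rho(w^j))\le
\begin{cases}
\theta+(1-\theta)J^j_i(J^j_i)^*&\text{if }\ell=\sigma_j(i),\\
\theta&\text{if }\ell\notin\sigma_j(I).
\end{cases}
\end{equation}
Call a family of operators indexed by $I$ \emph{null} if its members are compact and their norms tend to zero. For $X\in\fD$, set $\Theta_i(X)=J_i^*(1\otimes X)J_i$. The following lemma is a version of the constructions in \cite{Far,FS}.

\begin{lemma}\label{Lem:Theta}
The maps $\Theta_i$ induce a surjective unital *-homomorphism
\[
\Theta:\fD\to\prod_{i\in I}B(L)\Big/\bigoplus_{i\in I}\cK(L)
\]
that vanishes on the compact operators. If $\Theta(X)=0$, then $((1\otimes X)J^j_i)_{i\in I}$ is null for every $j$.
\end{lemma}

\begin{proof}
Put $\Delta_i(X)=(1-J_iJ_i^*)(1\otimes X)J_i$ and $M=M_{\sigma_1(i)}(\rho(w^1))$. We have $MJ_i=J_i$, and $1-M\ge1-\theta$ on the orthogonal complement of the range of $J_i$. Hence $\Delta_i(X)$ is the product of an operator of norm at most $(1-\theta)^{-1}$ with
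\[
(1-M)(1\otimes X)J_i=[1\otimes X,M](1\otimes Q_i)J_i .
\]
The latter is compact. Its norm is at most the maximum of $\|kQ_i\|$, where $k$ ranges over the finitely many compact operators $[X,\rho(w^1_g)]$ and $[X,\rho(w^1_g)^*]$. The $Q_i$ are pairwise orthogonal, so $\|kQ_i\|\to0$ for every compact $k$. Thus $(\Delta_i(X))_i$ is null. Since
\[
\Theta_i(X^*Y)-\Theta_i(X)^*\Theta_i(Y)=\Delta_i(X)^*\Delta_i(Y),
\]
the map $\Theta$ is a *-homomorphism. It annihilates each compact $k$, because $\|\Theta_i(k)\|\le\|kQ_i\|$. It is onto, because $\fD$ contains $0\oplus\bigoplus_i(1\otimes X_i)$ for every bounded family $(X_i)$ in $B(L)$.

If $\Theta(X)=0$, then $(1\otimes X)J_i=J_i\Theta_i(X)+\Delta_i(X)$ is null. Let $\Pi$ be the orthogonal projection of $\bar E_{\sigma_1(i)}$ onto $\bar E_{\sigma_j(i)}$. Then
\[
(1\otimes X)J^j_i=\big(d_{\sigma_1(i)}/d_{\sigma_j(i)}\big)^{1/2}(\Pi\otimes1)(1\otimes X)J_i .
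\]
The scalar is at most $4$, which proves the last assertion.
\end{proof}

\begin{lemma}\label{Lem:dominate}
Suppose that $(Z_n)$ is a countable null family of contractions $Z_n:L\to F_n\otimes H$, where each $F_n$ is finite-dimensional. Then there is a positive $k\in\cK(H)$ such that $Z_nZ_n^*\le1\otimes k$ for all $n$.
\end{lemma}

\begin{proof}
As the family is null, there are finite-rank projections $0=r_0\le r_1\le\cdots$ converging strongly to $1$ such that $\|(1\otimes(1-r_a))Z_n\|\le4^{-a}$ for all $a$ and $n$. Set
\[
k=\sum_{a\in\omega}4^{1-a}(r_{a+1}-r_a),\qquad
Y_n=\sum_{a\in\omega}2^{a-1}\big(1\otimes(r_{a+1}-r_a)\big)Z_n .
\]
Then $\|Y_n\|\le1$ and $Z_n=(1\otimes k^{1/2})Y_n$.
\end{proof}

The next lemma is the reason for including $U_s$ in $W_\sigma$. Its proof corrects a relation by multiplying with a compact perturbation of the identity, a device familiar from lifting theory \cite{LS}.

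\begin{lemma}\label{Lem:full}
Suppose that $\rho_\infty$ extends to an ample representation of $U_s^+$. Then $Q_\infty$ is a full projection in the kernel $\fJ$ of $\Theta$.
\end{lemma}

\begin{proof}
Clearly $Q_\infty\in\fJ$. Let $X=(X_0-\varepsilon)_+$, where $X_0\in\fJ$ is positive and $\varepsilon>0$. It suffices to show that $X^2$ belongs to the ideal generated by $Q_\infty$. Choose a positive contraction $h\in\fJ$ with $hX=X$. By Lemmas \ref{Lem:Theta} and \ref{Lem:dominate}, there is a positive compact $k$ such that
\[
(1\otimes h)J^j_i(J^j_i)^*(1\otimes h)\le1\otimes k\qquad\text{for all }i,j.
\]
Put $m=(1+k/\theta)^{-1/2}$ and $y^j_g=mh\rho(w^j_g)hm$. These are contractions. By \eqref{eq:gap}, for all $\ell$ and $j$,
\[
M_\ell(y^j)=(1\otimes mh)M_\ell(\rho(w^j))(1\otimes hm)\le1\otimes m(\theta+k)m=\theta .
\]
So the tuples $y^j$ are tame, and they define a unital representation $\varphi$ of $U_s^+$ on $H_\rho$. Since $m\equiv1$, $hX=X$, and $X\in\fD$, we have
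\[
\varphi(x^j_g)X\equiv X\rho(w^j_g)\qquad\text{and}\qquad\varphi(x^j_g)^*X\equiv X\rho(w^j_g)^* .
\]
Voiculescu's theorem gives an isometry $V:H_\rho\to H_\infty$ with $V\varphi(b)\equiv\rho_\infty(b)V$ for all $b\in U_s$. Regard $Y=VX$ as an operator on $H_\rho$. The relations above show that $Y\in\fD$. Furthermore, $Y=Q_\infty Y\in\fJ$ and $X^2=Y^*Q_\infty Y$.
\end{proof}

\subsection{The $\K$-homology groups}

\begin{theorem}\label{Thm:W}
Suppose that $\sigma$ is a labeling of $I$. Then $\K^1(W_\sigma)=0$, and $\K^0(W_\sigma)$ is free abelian with basis $([\ev_i])_{i\in I}$.
\end{theorem}

\begin{proof}
Take $L$ infinite-dimensional and $\rho_\infty$ as in Lemma \ref{Lem:full}. Then $\rho$ extends to an ample representation of $W_\sigma^+$, so $\K^p(W_\sigma)=\K_{1-p}(\fD)$.

The corner $Q_\infty\fJ Q_\infty=Q_\infty\fD Q_\infty$ is the dual algebra of the contractible algebra $U_s$, so it has trivial $\K$-theory. The inclusion of a full corner induces an isomorphism in $\K$-theory. For separable algebras this follows from \cite{Bro}. It extends to $\fJ$ by continuity, since $\fJ$ is the directed union of the separable subalgebras in which $Q_\infty$ is full. Hence $\K_*(\fJ)=0$, and $\Theta$ induces an isomorphism in $\K$-theory.

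The algebra $\prod_iB(L)$ has trivial $\K$-theory. So the range of $\Theta$ has trivial $\K_0$-group, and the index map identifies its $\K_1$-group with $\K_0(\bigoplus_i\cK(L))=\Z^{(I)}$. We conclude that $\K^1(W_\sigma)=0$, and that $[U]\mapsto(\operatorname{index}\Theta_i(U))_i$ is an isomorphism $\K^0(W_\sigma)\to\Z^{(I)}$. As $\rho(P_i)=J_iJ_i^*$, this isomorphism is $\xi\mapsto(\langle\xi,[P_i]\rangle)_i$. It sends $[\ev_i]$ to $\delta_i$.
\end{proof}

From now on we identify $\K^0(W_\sigma)$ with $\Z^{(I)}$.

\section{The range of definable $\K$-homology}\label{Sec:range}

We first realize every endomorphism of $\Z^{(\omega)}$, and then take mapping cones to obtain the existence half of Theorem \ref{Thm:B}. The converse is proved last. By (D2), it is enough to treat $p=0$ in both directions.

\subsection{Realizing endomorphisms}

For a partial function $\tau$ from $I$ to $I'$, let $\tau_*:\Z^{(I)}\to\Z^{(I')}$ send $\delta_i$ to $\delta_{\tau(i)}$ when $\tau(i)$ is defined, and to $0$ otherwise. If $\nu$ is a partial function from $I$ to itself whose forward orbits all terminate, then $1-\nu_*$ is invertible, with inverse $\sum_{a\in\omega}\nu_*^a$.

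\begin{proposition}\label{Prop:D}
There is a separable C*-algebra $D$ with $\K^0(D)=\Z^{(\omega)}$ and $\K^1(D)=0$ such that every endomorphism of $\K^0(D)$ is realizable.
\end{proposition}

\begin{proof}
We use Lemma \ref{Lem:fractions} and Theorem \ref{Thm:W} throughout.

\emph{Step 1: short moves.} Suppose that $\sigma$ is a labeling of $I$. For each $j$ there is a *-homomorphism $W\to W_\sigma$ with $w_g\mapsto w^j_g$. It is given by $x^1\mapsto x^j$ on $U_1$ and by $(a_\ell)_\ell\mapsto(a_{\sigma_j(i)}\oplus0)_i$ on the product. It induces $(\sigma_j)_*:\Z^{(I)}\to\Z^{(\PP)}$. Together with the quotient map onto $W_{\PP\setminus\sigma_j(I)}$, it gives a weak equivalence
\[
W\to W_\sigma\oplus W_{\PP\setminus\sigma_j(I)} .
\]
Hence $(\sigma_j^{-1})_*:\K^0(W)\to\K^0(W_\sigma)$ is realizable as well.

Call a partial injection $\tau$ of $\PP$ \emph{short} if $\ell/4\le\tau(\ell)\le4\ell$ on its domain. Then $\tau_*$ is a realizable endomorphism of $\K^0(W)$. To see this, split the domain according to whether $\tau(\ell)\le\ell$. Apply the preceding paragraph to the labeling $(\mathrm{id},\tau)$ of the first part and to the labeling $(\tau,\mathrm{id})$ of the second, and add the results.

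\emph{Step 2: partial injections.} By the prime number theorem, there is $c$ such that for each $t\in\omega$ the set $\PP_t$ of primes in $(2^{t+c},2^{t+c+1}]$ has at least $2(t+1)$ elements. Pick $p_t\in\PP_t$ and set $D=W_{\{p_t:t\in\omega\}}$. Identify $\K^0(D)$ with $\Z^{(\omega)}$ through $t\mapsto p_t$. By Step 1, the inclusion of $\K^0(D)$ into $\K^0(W)$ and the coordinate projection in the other direction are realizable.

Suppose that $\tau$ is a partial injection of $\omega$. For each $n$ in its domain, choose a finite chain of primes with one term from each $\PP_t$, as $t$ runs monotonically from $n$ to $\tau(n)$. A chain meets $\PP_t$ only if $n\le t$ or $\tau(n)\le t$, so at most $2(t+1)$ chains do. We can therefore choose the chains pairwise disjoint.

Let $\nu$ send each term of a chain, other than the last, to the next one. Let $a$ send $p_n$ to the first term of the $n$-th chain, and let $b$ send the last term of that chain to $p_{\tau(n)}$. All three are short. Thus $b_*(1-\nu_*)^{-1}a_*$ is realizable, and it restricts to $\tau_*$ on $\K^0(D)$.

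\emph{Step 3: arbitrary matrices.} Suppose that $g$ is a partial function from $\omega$ to $\omega$. Let $\nu$ send each point of its domain to the next smaller point of the same fiber, if there is one. This is a partial injection, and
\[
(1-\nu_*)^{-1}\delta_n=\sum\{\delta_{n'}:n'\le n,\ g(n')=g(n)\}
\]
for $n$ in the domain of $g$. If $g_0$ is the restriction of $g$ to the minima of its fibers, then $g_*=(g_0)_*(1-\nu_*)^{-1}$. So $g_*$ is realizable by Step 2. If the fibers are finite, let $g_1(n)=\max g^{-1}(n)$ for $n$ in the range of $g$. Then
\[
g^!=(1-\nu_*)^{-1}(g_1)_*:\ \delta_n\mapsto\sum_{g(n')=n}\delta_{n'}
\]
is also realizable.

Now suppose that $f$ is an endomorphism of $\Z^{(\omega)}$ whose matrix has nonnegative entries. Regard it as the adjacency matrix of a directed multigraph on $\omega$ in which each vertex emits finitely many edges. Number the edges by elements of $\omega$, and let $g$ and $g'$ be the source and target maps. Then $f=g'_*g^!$ is realizable. Every endomorphism is a difference of two such maps.
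\end{proof}

\subsection{Realizing groups with a Polish cover}

Set $F=\Z^{(\omega)}$, with the discrete topology. Every non-Archimedean abelian Polish group $\hat G$ is a continuous homomorphic image of $F^\omega$. Indeed, take a neighborhood basis of open subgroups $\hat G=V_0\supseteq V_1\supseteq\cdots$ and homomorphisms $\gamma_k:F\to V_k$ with $\gamma_k(F)+V_{k+1}=V_k$. Then $\gamma(x)=\sum_k\gamma_k(x_k)$ is continuous and onto.

\begin{proposition}\label{Prop:existence}
Suppose that $\hat G/N$ is a group with a non-Archimedean abelian Polish cover. Then it is definably isomorphic to $\K^0(A)$ for some separable C*-algebra $A$.
\end{proposition}

\begin{proof}
Fix $\gamma:F^\omega\to\hat G$ as above, and let $N'=\gamma^{-1}(N)$. We may identify $N'$ with the closed subgroup $\{(x,y):\gamma(x)=y\}$ of $F^\omega\times N$, where $N$ carries its Polish topology. This subgroup is non-Archimedean, so it is a continuous homomorphic image of $F^\omega$. Hence $N'$ is the range of a continuous endomorphism $\partial$ of $F^\omega$. By (D1), $F^\omega/N'$ and $\hat G/N$ are definably isomorphic.

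By continuity, there are $n(k)\in\omega$ and endomorphisms $\partial_{kj}$ of $F$ such that
\[
(\partial x)_k=\sum_{j\le n(k)}\partial_{kj}x_j .
\]
By Proposition \ref{Prop:D} and Lemma \ref{Lem:fractions}, there are a weak equivalence $\beta:D\to D'$ and elements $\alpha_{kj}\in\KK(D,D')$ with $\partial_{kj}=\alpha_{kj}^*(\beta^*)^{-1}$. Let $\iota_j$ be the inclusion of the $j$-th summand of $\bigoplus_jD'$. Let $\alpha:\bigoplus_kD\to\bigoplus_jD'$ be the morphism whose $k$-th component is $\sum_{j\le n(k)}\iota_j\alpha_{kj}$. Complete it to a triangle
\[
A\longrightarrow\bigoplus_kD\overset{\alpha}{\longrightarrow}\bigoplus_jD' .
\]
Identify the $\K^0$-groups of both sums with $F^\omega$, using $\beta^*$ for the second. Then $\alpha^*=\partial$. As $\K^1(\bigoplus_jD')=0$, we obtain an exact sequence
\[
F^\omega\overset{\partial}{\longrightarrow}F^\omega\longrightarrow\K^0(A)\longrightarrow0 .
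\]

It remains to check definability. The identification $\K^0(D)\to F$ is definable, because $\K^0(D)$ consists of countably many Borel classes. By (D2), the bijection $\K^0(\bigoplus_kD)\to F^\omega$ is definable, and by (D1) so is its inverse. Using (D2) again, the surjection $F^\omega\to\K^0(A)$ is definable. It induces a definable bijection $F^\omega/N'\to\K^0(A)$, which is a definable isomorphism by (D1).
\end{proof}

\subsection{Polish covers of $\K$-homology groups}

The following proposition completes the proof of Theorem \ref{Thm:B}.

\begin{proposition}\label{Prop:necessity}
Suppose that $A$ is a separable C*-algebra. Then $\K^0(A)$ is definably isomorphic to a group with a non-Archimedean abelian Polish cover.
\end{proposition}

\begin{proof}
By (D2), we can replace $A$ with $C=qA$. Fix a dense sequence $(c_n)$ in the unit ball of $C$. Define the \emph{size} of a Cuntz pair by
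\[
|\alpha|=\sup_n2^{-n-1}\|\alpha_+(c_n)-\alpha_-(c_n)\|\le1 .
\]
For pairs of size at most $2^{-k}$, write $\alpha\sim_k\beta$ if, after adding degenerate pairs and conjugating by a unitary, they are joined by a path of pairs of size at most $2^{-k}$. This is an equivalence relation, and $\sim_0$ is equality in $\K^0(C)$. We use two rules.

\begin{itemize}
\item[(a)] Suppose that $\alpha_j\sim_{k_j}\beta_j$ with $k_j\ge k$, where either there are finitely many $j$ or $k_j\to\infty$. Then $\bigoplus_j\alpha_j$ and $\bigoplus_j\beta_j$ are Cuntz pairs, and $\bigoplus_j\alpha_j\sim_k\bigoplus_j\beta_j$.
\item[(b)] We have $(\varphi,\psi)\oplus(\psi,\chi)\sim_k(\varphi,\chi)$ if $k=0$, or if $|(\varphi,\psi)|+|(\psi,\chi)|\le2^{-k}$, or if $\chi=\varphi$ and $|(\varphi,\psi)|\le2^{-k}$.
\end{itemize}
For (a), take the direct sum of the paths. For (b), use the path $(\varphi\oplus\psi,\,r_t(\psi\oplus\chi)r_t^*)$, where $r_t$ is the rotation by $t\in[0,\pi/2]$. The difference of its components is $e_{11}\otimes(\varphi-\psi)+r_te_{22}r_t^*\otimes(\psi-\chi)$, which gives the stated bounds.

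\emph{The cover.} Choose a countable dense set $\Psi\subseteq\Hom(C,\cK)$ containing $0$, for the topology of pointwise norm convergence. Let $Y_k$ be the set of pairs in $\Psi\times\Psi$ of size at most $2^{-k}$. Put $X=\prod_k\Z^{(Y_k)}$, and let $X_k$ be the open subgroup on which the coordinates below $k$ vanish.

For $x\in X$, define a Cuntz pair $\alpha(x)$ as a direct sum over $l\in\omega$, $(\varphi,\psi)\in Y_l$, and $n\ge1$. The corresponding summand is $(\varphi,\psi)$ if $n\le x_l(\varphi,\psi)$, it is $(\psi,\varphi)$ if $n\le-x_l(\varphi,\psi)$, and it is $(0,0)$ otherwise. The map $x\mapsto\alpha(x)$ is continuous. Cancelling opposite summands by (b), separately for each $l$, and applying (a), we get
\begin{equation}\label{eq:add}
\alpha(x)\oplus\alpha(y)\sim_k\alpha(x+y),\qquad
\bigoplus_{j\ge k}\alpha(x^{(j)})\sim_k\alpha\Big(\sum_{j\ge k}x^{(j)}\Big)
\end{equation}
for $x,y\in X_k$ and $x^{(j)}\in X_j$. In both cases, each $l$ requires only finitely many cancellations. In particular, $x\mapsto[\alpha(x)]$ is a definable homomorphism $X\to\K^0(C)$.

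\emph{Surjectivity.} Every class is represented by $(\varphi,0)$ for some $\varphi\in\Hom(C,\cK)$. Let $\psi_0=0$, and for $k\ge1$ choose $\psi_k\in\Psi$ with $|(\varphi,\psi_k)|\le2^{-k-2}$. Then $(\psi_{k+1},\psi_k)\in Y_k$. Let $x\in X$ have these basis elements as its coordinates. By (b),
\[
(\varphi,\psi_{k+1})\oplus(\psi_{k+1},\psi_k)\sim_k(\varphi,\psi_k).
\]
Sum over $k$ using (a), and cancel the class of $\bigoplus_{k\ge1}(\varphi,\psi_k)$. This gives $[\alpha(x)]=[(\varphi,0)]$.

\emph{The kernel.} Set $N_k=\{x\in X_k:\alpha(x)\sim_k(0,0)\}$. By \eqref{eq:add}, these form a decreasing sequence of subgroups, and $N=N_0$ is the kernel of $X\to\K^0(C)$. Take them as a neighborhood basis of $0$ in $N$. The resulting group topology is metrizable and finer than the one induced by $X$. It is complete: if $x^{(j)}\in N_j$ for all $j$, then $\sum_{j\ge k}x^{(j)}\in N_k$ by \eqref{eq:add} and (a). By (D1), it only remains to prove that $N$ is separable, that is, that each $N/N_k$ is countable.

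Suppose that $N/N_k$ is uncountable. For each $x$ in a set of coset representatives, choose a *-homomorphism $h_x:qC\to C([0,1],\cK)$ that is a homotopy from $q(\alpha(x))$ to $0$. The points $(x,h_x)$ form an uncountable subset of a separable metrizable space. So there are distinct representatives $z_n$, for $n\le\omega$, such that $(z_n,h_{z_n})\to(z_\omega,h_{z_\omega})$. These homotopies show that the family $(\alpha(z_n))_{n\le\omega}$ and the constant family $\alpha(z_\omega)$ both define the zero class in $\KK(C,C(\omega+1))$.

Put $y_n=z_n-z_\omega$. The relation $\alpha(z_\omega)\oplus\alpha(y_n)\sim_0\alpha(z_n)$ is obtained by permuting and rotating summands for each $l$, in a way that depends only on the $l$-th coordinates of $z_\omega$ and $y_n$. These coordinates are locally constant in $n\in\omega+1$, so the construction is continuous in $n$. Therefore $(\alpha(y_n))_{n\le\omega}$ also has class zero.

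Since $y_\omega=0$, this is the image of the class of $(\alpha(y_n))_{n<\omega}$ in $\KK(C,c_0)$. The map $\KK(C,c_0)\to\KK(C,C(\omega+1))$ is injective by split exactness. Thus $(\alpha(y_n))_{n<\omega}$ is homotopic to $(0,0)$ through pairs that agree modulo $c_0\otimes\cK$. The size of the $n$-th coordinate of this homotopy tends to zero, uniformly along the path. Since also $y_n\to0$ in $X$, we get $y_n\in N_k$ for large $n$. This contradicts the choice of the $z_n$.
\end{proof}

\section{Unitary equivalence modulo compacts}\label{Sec:operators}

We attach to each tree a C*-algebra whose Fredholm modules detect infinite branches, and then encode this algebra in a single operator. The last subsection compares $\approx$ with isomorphism of graphs.

\subsection{The C*-algebra of a tree}

List the primes as $\ell_0,\ell_1,\dots$. Let $E=\CC\varepsilon\oplus\bigoplus_mE_{\ell_m}$, where $\varepsilon$ is a unit vector, and fix unit vectors $\varepsilon_m\in E_{\ell_m}$. For a finite or infinite sequence $s$ in $\omega$ and for $t\in\omega^{<\omega}$, set
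\[
n(s,t)=
\begin{cases}
m&\text{if }t^\frown m\text{ is an initial segment of }s,\\
\infty&\text{if }t=s,\\
-1&\text{otherwise.}
\end{cases}
\]
Define operators on $E$ as follows. If $m\le n(s,t)$, then $v^s_{t,m}$ is the rank-one partial isometry from $\varepsilon$ to $\varepsilon_m$. Otherwise it is $0$. For $g\in\Sigma$, let $u^s_{t,g}=\bigoplus_{m\le n(s,t)}\pi_{\ell_m}(g)$, extended by $0$.

Suppose that $T$ is a nonempty tree. For $s\in\omega^{<\omega}$, let $s_T$ be the longest initial segment of $s$ that lies in $T$. On the space $H_0=\bigoplus_{s\in\omega^{<\omega}}E$, which does not depend on $T$, put
\[
v_{t,m}=\bigoplus_sv^{s_T}_{t,m},\qquad u_{t,g}=\bigoplus_su^{s_T}_{t,g}.
\]
These operators are strong-* continuous functions of $T$. Let $B_T$ be the C*-algebra that they generate together with $1$. The projections $q_{t,m}=v_{t,m}^*v_{t,m}$ satisfy
\begin{equation}\label{eq:tree}
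q_{t,m}=q_{t^\frown m,0}+q_{t,m+1},\qquad\text{and}\qquad q_{t,0}=0\ \text{ for }t\notin T.
\end{equation}
Set $e=q_{\varnothing,0}$. In each summand this is the projection onto $\CC\varepsilon$.

\begin{proposition}\label{Prop:tree}
The tree $T$ has an infinite branch if and only if $\langle\xi,[e]\rangle=1$ for some $\xi\in\K^0(B_T)$.
\end{proposition}

\begin{proof}
Suppose that $b$ is an infinite branch. Each initial segment $b|k$ gives a unital representation of $B_T$ on $E$. For $k>|t|$ we have $n(b|k,t)=n(b,t)$. So these representations converge pointwise in norm to a unital representation $\varphi$ with $\varphi(v_{t,m})=v^b_{t,m}$ and $\varphi(u_{t,g})=u^b_{t,g}$. All these operators have finite rank, so $\varphi(B_T)\subseteq\cK(E)+\CC1$. Let $\psi(a)$ be the scalar part of $\varphi(a)$. Then $(\varphi,\psi)$ is a Cuntz pair. Its pairing with $e$ is $1$, because $\varphi(e)$ has rank one and $\psi(e)=0$.

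Conversely, suppose that $\langle\xi,[e]\rangle=1$. Fix $t$. The assignment $w_g\mapsto u_{t,g}$ defines a *-homomorphism $W\to B_T$, being a direct sum of representations $\ev_\ell$ and a zero representation. Let $p_m\in B(E_{\ell_m})\subseteq W$ be the projection onto $\CC\varepsilon_m$. It is sent to $v_{t,m}v_{t,m}^*$, which is equivalent to $q_{t,m}$.

By Theorem \ref{Thm:W}, the pullback of $\xi$ to $W$ is a \emph{finite} combination of the classes $[\ev_\ell]$. Hence $\langle\xi,[q_{t,m}]\rangle=0$ for all large $m$. For such $m$, \eqref{eq:tree} gives
\[
\langle\xi,[q_{t,0}]\rangle=\sum_{n<m}\langle\xi,[q_{t^\frown n,0}]\rangle .
\]
Thus the set of $t$ with $\langle\xi,[q_{t,0}]\rangle\ne0$ contains $\varnothing$, is contained in $T$, and contains an immediate successor of each of its elements. It follows that $T$ has an infinite branch.
\end{proof}

\subsection{Absorbing the shift}

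Let $\DD$ be the open unit disc, $z$ its coordinate, and $f=1-|z|$. Let $b_1,b_2,\dots$ list $\re z$, $\im z$, and the real and imaginary parts of all $v_{t,m}$ and $u_{t,g}$, in an order independent of $T$. Together with $1$, these self-adjoint contractions generate $C(\overline\DD,B_T)$. Let $(e_{jk})$ be the matrix units on $\ell^2(\omega)$. On $H_0\otimes\ell^2(\omega)$, put
\[
p=e\otimes e_{00},\qquad\Lambda=\sum_{j\in\omega}(2+2^{-j})\,1\otimes e_{jj}.
\]
Define two continuous self-adjoint functions from $\overline\DD$ to $M(B_T\otimes\cK)$ by
\begin{align*}
h_1&=(\re z)p+\Lambda(1-p)+f\sum_{j\ge1}2^{-j-2}\,b_j\otimes e_{jj},\\
h_2&=(\im z)p+f\sum_{j\ge0}2^{-j}\,1\otimes(e_{j,j+1}+e_{j+1,j}).
\end{align*}
Set $r=h_1+ih_2$, and let $A_T$ be the unital C*-algebra generated by $r$.

\begin{lemma}\label{Lem:generate}
The algebra $A_T$ contains $C(\overline\DD)p$, and it contains $I_T=C_0(\DD)\otimes B_T\otimes\cK$ as an ideal. The quotient is $C(\TT\sqcup Z)$ for a countable compact set $Z\subseteq[2,3]$, and the image of $r$ is the identity function.
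\end{lemma}

\begin{proof}
The element $h_1$ is block diagonal with respect to the projections $p$, $(1-e)\otimes e_{00}$, and $1\otimes e_{jj}$ for $j\ge1$. The spectra of its blocks lie in
\[
[-1,1],\qquad\{3\},\qquad\big[2+\tfrac34\,2^{-j},\ 2+\tfrac54\,2^{-j}\big],
\]
respectively. Each of these sets has positive distance from the union of the others. So all these projections belong to $A_T$.

Compressing $h_1$ and $h_2$, we see that $A_T$ contains $zp$, $f\otimes e_{j,j+1}$, and $fb_j\otimes e_{jj}$. The first gives $C(\overline\DD)p$. The elements of the second kind generate $C^*(f)\otimes\cK$. Multiplying by those of the third kind, and using that $f^nC^*(f)$ is dense in $C^*(f)$, we obtain $C^*(f)w\otimes\cK$ for every word $w$ in the $b_j$. These subspaces span a dense subspace of $I_T$.

Finally, $r$ agrees modulo $I_T$ with $zp+\Lambda(1-p)$. For $g\in C(\overline\DD)$, we have $gp\in I_T$ exactly when $g$ vanishes on $\TT$. The description of the quotient follows.
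\end{proof}

Let $\chi:A_T\to C(\TT)$ be the quotient map followed by restriction to $\TT$. Let $[S]$ be the class of the Toeplitz extension, which generates $\K^1(C(\TT))\cong\Z$.

\begin{lemma}\label{Lem:boundary}
The class $\chi^*[S]\in\K^1(A_T)$ vanishes if and only if $T$ has an infinite branch.
\end{lemma}

\begin{proof}
The map $g\mapsto gp$ gives a morphism of extensions
\[
\begin{array}{ccccccccc}
0&\to&C_0(\DD)&\to&C(\overline\DD)&\to&C(\TT)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow&&\\
0&\to&I_T&\to&A_T&\to&C(\TT\sqcup Z)&\to&0.
\end{array}
\]
Both rows are semi-split, as their quotients are commutative. They therefore have natural six-term sequences in $\K$-homology \cite[Chapter 5]{HR}. Since $\K^1(C(Z))=0$, the right vertical map identifies $\K^1(C(\TT\sqcup Z))$ with $\K^1(C(\TT))$. By exactness, $\chi^*[S]=0$ if and only if the boundary map $\K^0(I_T)\to\K^1(C(\TT))$ is onto.

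By naturality, this boundary map is the restriction $\K^0(I_T)\to\K^0(C_0(\DD))$ followed by the boundary map of the top row. The latter is an isomorphism. Under Bott periodicity and stability, the restriction becomes the map $\K^0(B_T)\to\Z$, $\xi\mapsto\langle\xi,[e]\rangle$. Now apply Proposition \ref{Prop:tree}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:A}]
Fix a dense sequence $(z_n)$ in $\overline\DD$ that contains $1$ and repeats each of its terms infinitely often. Then $\rho(a)=\bigoplus_na(z_n)$ is an ample representation of $A_T$, on a space that does not depend on $T$. Identify this space with $H$, and set $R_T=\rho(r)$. The map $T\mapsto R_T$ is bounded and strong-* continuous. We claim that the following are equivalent:
\begin{enumerate}
\item $T$ has an infinite branch;
\item $R_T\oplus S$ and $R_T$ are unitarily equivalent in the Calkin algebra;
\item $R_T\oplus S\approx R_T$.
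\end{enumerate}

Let $\tau_0$ be the trivial extension of $A_T$ defined by $\rho$. Let $\tau_1$ be the direct sum of $\tau_0$ and the pullback of the Toeplitz extension along $\chi$. Both are injective, unital, and semi-split. They send the generator $r$ to the images of $R_T$ and $R_T\oplus S$ in the Calkin algebra. Their classes in $\K^1(A_T)=\Ext(A_T^+)^{-1}$ are $0$ and $\chi^*[S]$.

These classes agree exactly when $\tau_0\oplus0$ and $\tau_1\oplus0$ are conjugate by a unitary operator. Compressing such an operator to the first summand gives a unitary of the Calkin algebra that conjugates $\tau_0$ to $\tau_1$. Conversely, if $u$ is such a unitary, then $u\oplus u^*$ lifts to a unitary operator. So (1) and (2) are equivalent by Lemma \ref{Lem:boundary}.

Clearly (3) implies (2). For the converse, note that $r(1)$ is the identity on the range of $p$. Thus $R_T$ is the identity on an infinite-dimensional reducing subspace, and it commutes with essentially unitary operators of every index. We can therefore modify a unitary witnessing (2) so that it has index zero. It then lifts to a unitary operator, which gives (3).

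Both equivalence relations are analytic, since the compact operators form a Borel subset of $B(H)$. By the claim, the maps $T\mapsto R_T$ and $T\mapsto(R_T\oplus S,R_T)$ reduce the set of trees with an infinite branch to the sets in the statement.
\end{proof}

\subsection{Comparison with countable structures}

We use two obstructions to Borel reducibility. By Hjorth's theorem \cite{Hjo}, the orbit relation of a turbulent Polish group action is not Borel reducible to isomorphism of countable graphs. This applies to the translation action on $\TT^\PP$ of the group of sequences that converge to $1$, with the supremum metric.

The second obstruction is due to Lupini and Panagiotopoulos \cite{LP}, and is a consequence of their results on Becker embeddings. Suppose that a Polish group $G$ acts continuously on a Polish space. Suppose also that $y\in Gx$ whenever $g_nx\to y$ for a sequence $(g_n)$ that is left Cauchy, meaning that $g_n^{-1}g_m\to1$ as $n,m\to\infty$. Then equality of countable sets of reals is not Borel reducible to the orbit relation. Hence isomorphism of countable graphs is not reducible to it either.

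\begin{proof}[Proof of Theorem \ref{Thm:C}]
Consider the representation $\rho=\bigoplus_\ell\ev_\ell$ of $W$. For $\lambda\in\TT^\PP$, put $u_\lambda=\bigoplus_\ell\lambda_\ell1_{E_\ell}$. Let $a_1,\dots,a_n$ be the real and imaginary parts of $u_\lambda$ and of the $\rho(w_g)$, and set
\[
R_\lambda=\sum_{j=1}^n(3j+a_j)\otimes e_{jj}+i\sum_{j=1}^{n-1}1\otimes(e_{j,j+1}+e_{j+1,j}).
\]
If $\lambda-\mu\in c_0$, then $R_\lambda\equiv R_\mu$. Conversely, suppose that $R_\lambda\approx R_\mu$. The matrix units $1\otimes e_{jk}$ are obtained from $R_\lambda$ by functional calculus and multiplication, in a way that does not depend on $\lambda$. So the implementing unitary has the form $X\otimes1$ modulo compacts. Here $X$ is essentially unitary, commutes with $\rho(W)$ modulo compacts, and satisfies $Xu_\lambda\equiv u_\mu X$. Apply Lemma \ref{Lem:Theta} with $L=\CC$ and $H_\infty=0$. The range of $\Theta$ is then the commutative algebra $\ell^\infty/c_0$, so $\Theta(u_\lambda)=\Theta(u_\mu)$. This says that $\lambda-\mu\in c_0$. By Hjorth's theorem, $\approx$ is not Borel reducible to isomorphism of graphs.

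For the other direction, let $U_\cK$ be the group of unitaries in $1+\cK(H)$ with the norm topology, and give $U(H)$ the strong topology. The Polish group $G=U_\cK^2\rtimes U(H)$ acts continuously on $U(H)^2$ by
\[
(v_1,v_2,u)\cdot(x_1,x_2)=(v_1ux_1u^*,\ v_2ux_2u^*).
\]
Its orbit relation is simultaneous unitary equivalence modulo compacts. Taking the Cayley transforms of the real and imaginary parts reduces $\approx$ to this relation.

Suppose that $g_n=(v_{n,1},v_{n,2},u_n)$ is left Cauchy and $g_nx\to y$. Then each $(v_{n,j})_n$ converges in $U_\cK$, and $(u_n)$ converges strongly to an isometry $V$. After moving $y$ within its orbit, we may assume that $u_nx_ju_n^*\to y_j$ for $j=1,2$. Then $\varphi(a)=\lim_nu_nau_n^*$ exists in the strong-* topology for all $a\in C^*(x_1,x_2)$. It defines a unital representation with $\varphi(x_j)=y_j$ and $\varphi(a)V=Va$. So $\varphi$ is unitarily equivalent to $\mathrm{id}\oplus\varphi'$, where $\varphi'$ is its restriction to $(VH)^\perp$. If $a$ is compact, then $u_nau_n^*\to VaV^*$ in norm, so $\varphi'(a)=0$. By Voiculescu's theorem, $y\in Gx$. The obstruction of \cite{LP} now shows that isomorphism of graphs is not Borel reducible to $\approx$.
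\end{proof}

\end{document}
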